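\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\usepackage{cleveref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\IH}{\mathbb H}
\newcommand{\IE}{\mathbb E}
\newcommand{\IV}{\mathbb V}
\newcommand{\A}{\mathcal A}
\newcommand{\DD}{\mathcal D}
\newcommand{\mov}{\mathrm{mov}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
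\numberwithin{equation}{section}
\crefname{section}{Section}{Sections}
\crefname{subsection}{Section}{Sections}

\begin{document}

\title{\bf Horospherical means of Siegel modular forms and the asymptotic slope of $\A_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the vanishing order of a Siegel modular form of genus $g$ at the boundary by averaging its norm over the level sets of the moment map of the circle action at the cusp, and deduce that the effective slope and the moving slope of the moduli space of principally polarized abelian varieties are both asymptotic to $4\pi^2e/g$ as $g$ grows to infinity, so that the upper bound given by Tai's dimension count is asymptotically sharp.
\end{abstract}

\section{Introduction}

For an integer $g\geq 2$, let $\IH_g$ be the Siegel upper half-space, and let $M_k$ be the space of Siegel modular forms of weight $k$ for $\Sp(2g,\Z)$. Writing a point of $\IH_g$ in blocks as
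\begin{equation}\label{blocks}
Z=\begin{pmatrix}Z'&z\\ z^t&w\end{pmatrix}\quad\text{with}\quad Z'\in\IH_{g-1}\,,~z\in\C^{g-1}\,,~w\in\C\,,
\end{equation}
every $F\in M_k$ has a \emph{Fourier--Jacobi expansion}
\begin{equation}\label{FJ}
F(Z)=\sum_{j\geq 0}\,\phi_j(Z',z)\,e^{2\pi ijw}\,.
\end{equation}
If $F\neq 0$, its \emph{vanishing order} $\ord F$ is the least $j$ such that $\phi_j\not\equiv 0$, and its \emph{slope} is $k/\ord F$. This paper is about the number
\begin{equation}\label{sgdef}
s_g:=\inf\Big\{\,\frac{k}{\ord F}~\Big|~F\in M_k\setminus\{0\}\,,~\ord F\geq 1\Big\}\,,
\end{equation}
which measures how many terms of \eqref{FJ} are needed to determine a modular form of large weight.

Geometrically, let $\A_g:=\Sp(2g,\Z)\backslash\IH_g$ be the moduli space of principally polarized abelian varieties, and let $\lambda$ and $\delta$ be the Hodge class and the boundary class of its perfect cone compactification $\overline\A_g$. The closure of the zero divisor of $F$ has class $k\lambda-(\ord F)\,\delta$, and $s_g$ is the \emph{effective slope} of $\A_g$: the pseudoeffective cone of $\overline\A_g$ is spanned by $\delta$ and $s_g\lambda-\delta$. Allowing only divisors that move in a linear system without fixed component gives the \emph{moving slope} $s_g^{\mov}\geq s_g$. The problem of computing these invariants is surveyed by Grushevsky in \cite[\S\,5]{Gru09} and by Chen, Farkas and Morrison in \cite{CFM13}. The effective slope equals $10$, $9$, $8$ and $54/7$ for $g=2,3,4$ and $5$ respectively. We refer to Grushevsky, Ibukiyama, Mondello and Salvati Manni \cite{GIMS24} for these values and for the moving slope, and to Wang \cite{Wan26} for recent work in genus $6$.

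In large genus, the known upper bound goes back to the dimension count of Tai in \cite{Tai82}. As worked out by Grushevsky in \cite[Th.\,5.19]{Gru09} following Salvati Manni, it reads
\begin{equation}\label{taudef}
s_g\leq\tau_g:=\frac{4\pi^2}{\big(2\,\zeta(2g)\,g!\big)^{1/g}}=\frac{4\pi^2e}{g}\Big(1+O\Big(\frac{\log g}{g}\Big)\Big)\,.
\end{equation}
Lower bounds have been obtained by combining the maximum principle with the geometry of numbers, following Siegel \cite{Sie39}, Eichler \cite{Eic75} and Freitag \cite{Fre83}. In this way, Poor and Yuen reached in \cite{PY00} a bound of order $g^{-2}$. Very recently, Bakker and Grushevsky found the correct order of magnitude, proving in \cite[Th.\,1.2]{BG26} that
\begin{equation}\label{BG}
s_g\geq\frac{2\pi^2}{\big((g+1)!\big)^{1/g}}=\Big(\frac12+o(1)\Big)\,\frac{4\pi^2e}{g}\,.
\end{equation}
The remaining factor of $2$ comes from the sphere packing problem. As we recall in Remark~\ref{maxrmk}, the maximum principle gives $s_g\geq 4\pi/\gamma_{2g}$, where $\gamma_{2g}$ is Hermite's constant, and \eqref{BG} corresponds to Blichfeldt's estimate for $\gamma_{2g}$. The estimate of Kabatiansky and Levenshtein in \cite{KL78} would raise the factor $\frac12$ to about $0.57$. To reach the factor $1$ along these lines, one would have to show that no symplectic lattice packs spheres exponentially better than a random one, which is an open problem.

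In this paper, we close the gap by an argument that uses no packing bound at all. Our main result is the following.

\begin{theorem}\label{mainth}
For any $g\geq 2$, every non-zero Siegel modular form $F\in M_k$ satisfies
\begin{equation}\label{ordmain}
\ord F\leq\big(41\,g^4\big)^{1/g}\;\frac{k}{\tau_g}\,,
\end{equation}
so that $(41\,g^4)^{-1/g}\,\tau_g\leq s_g\leq\tau_g$. Furthermore, as $g\to\infty$, we have
\begin{equation}\label{asymain}
s_g=\frac{4\pi^2e}{g}\Big(1+O\Big(\frac{\log g}{g}\Big)\Big)\quad\text{and}\quad s_g^{\mov}=\frac{4\pi^2e}{g}\Big(1+O\Big(\frac{\log g}{g}\Big)\Big)\,.
\end{equation}
\end{theorem}

In other words, no modular form vanishes at the boundary substantially faster than those whose existence is forced by counting linear conditions. The lower bound of Theorem~\ref{mainth} is stronger than \eqref{BG} for all $g\geq 20$. We prove \eqref{ordmain} in Theorem~\ref{effth} and treat the moving slope in Theorem~\ref{movth}. By duality, we also find in Corollary~\ref{curvecor} the asymptotically optimal inequality between the boundary degree and the Hodge degree of a curve through a general point of $\overline\A_g$.

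The proof rests on the circle action given by the real translations of $w$. This action lives on the covering of $\A_g$ which parametrizes a symplectic lattice together with a primitive vector up to sign. Its moment map is $\ell/4\pi$, where $\ell$ is the squared length of that vector, and \eqref{FJ} is the associated weight decomposition. A form of weight $k$ and vanishing order $m$ only involves weights $j\geq m$, so that its norm decays on average in the region $\{\ell<4\pi m/k\}$. This is the \emph{forbidden region} familiar from the work of Ross and Singer \cite{RS17} and of Zelditch and Zhou \cite{ZZ19} on partial Bergman kernels. On the other hand, the level sets of $\ell$ are close to equidistributed in $\A_g$ as soon as a random symplectic lattice has many vectors of squared length at most $\ell$, and the threshold for this is precisely $\ell=4\pi/\tau_g$. We deduce this from the second moment formula of Kelmer and Yu in \cite{KY21}, in the spirit of the equidistribution of closed horocycles studied by Sarnak in \cite{Sar81}.

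Decay and equidistribution are incompatible for a function whose $L^1$-norm and $L^2$-norm are comparable. The last ingredient is that a small power of the norm of any cusp form has this property, with a constant independent of the form, of its weight and of the genus. This follows from the bounds of Oh \cite{Oh02} on matrix coefficients, by a variant of the passage from spectral gap to concentration due to Gromov and Milman \cite{GM83}.

Theorem~\ref{mainth} places the ratio $(\tau_g/s_g)^g$ between $1$ and $41\,g^4$. We do not determine its rate of growth, which governs the second term in the expansion of $s_g$. For $g=2,3,4,5$ it is approximately $3.6$, $6.9$, $12.3$ and $14.6$, and it would be interesting to know whether it remains comparable to $\dim\A_g$ in large genus.

\section{Siegel modular forms and symplectic lattices}\label{backsec}

We fix the notation in \cref{setting}, where we also state Tai's dimension count. We then state the two results from the literature on which our lower bound depends, concerning random symplectic lattices in \cref{momsec} and unitary representations of the symplectic group in \cref{gapsec}.

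\subsection{Setting}\label{setting}

Throughout the paper, we fix $g\geq 2$ and set $N:=\dim\A_g=g(g+1)/2$. We write
\[
G:=\Sp(2g,\R)\,,\qquad\Gamma:=\Sp(2g,\Z)\,,\qquad K:=G\cap\mathrm O(2g)\,.
\]
An element $u=\left(\begin{smallmatrix}A&B\\ C&D\end{smallmatrix}\right)\in G$ acts on $Z=X+iY\in\IH_g$ by $u\cdot Z=(AZ+B)(CZ+D)^{-1}$. The stabilizer of $iI$ is $K$, and
\begin{equation}\label{imtransf}
\det\im(u\cdot Z)=|\det(CZ+D)|^{-2}\det Y\,.
\end{equation}
We identify functions on $\A_g=\Gamma\backslash G/K$ with $\Gamma$-invariant functions on $\IH_g$, and with right $K$-invariant functions on $\Gamma\backslash G$. The invariant probability measure on $\Gamma\backslash G$ induces a probability measure $\nu$ on $\A_g$, proportional to $(\det Y)^{-g-1}\,dX\,dY$. For a real function $f\in L^2(\A_g,\nu)$, we write
\[
\IE[f]:=\int_{\A_g}f\,d\nu\quad\text{and}\quad\IV[f]:=\IE[f^2]-\IE[f]^2\,.
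\]

The space $M_k$ consists of the holomorphic functions $F:\IH_g\to\C$ such that $F(u\cdot Z)=\det(CZ+D)^kF(Z)$ for all $u\in\Gamma$. The \emph{Petersson norm} of $F\in M_k$ is the function on $\A_g$ defined by
\[
\|F\|^2(Z):=(\det Y)^k\,|F(Z)|^2\,.
\]
A non-zero form satisfies $\ord F\geq 1$ if and only if it is a cusp form. In that case $k>0$ and $\|F\|$ is bounded, see \cite[Ch.\,I]{Fre83}. There is a constant $c_g>0$ such that
\begin{equation}\label{dimMk}
\dim M_k\sim c_g\,k^N\quad\text{as $k\to\infty$ through even integers.}
\end{equation}

For $m>0$, let $M_k[m]\subset M_k$ be the subspace of forms with $\phi_j\equiv 0$ for all $j<m$. Its codimension is at most the sum of the dimensions of the spaces of Jacobi forms of weight $k$ and index $j<m$. Comparing this sum with $\dim M_k$ gives the following result, with $\tau_g$ as in \eqref{taudef}.

\begin{theorem}[{\cite{Tai82}, \cite[Th.\,5.19 and its proof]{Gru09}}]\label{Taith}
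For any $t>0$, we have
\begin{equation}\label{Taicount}
\limsup_{k\to\infty,~k\text{ even}}\frac{\dim M_k[tk]}{\dim M_k}\geq 1-(t\,\tau_g)^g\,.
\end{equation}
In particular, $s_g\leq\tau_g$.
\end{theorem}

The quantitative form \eqref{Taicount} will only be used for the moving slope.

\subsection{Moments of Siegel transforms}\label{momsec}

We view $\R^{2g}$ as a space of row vectors with its Euclidean norm $|\cdot|$. To a point $Z=u\cdot iI\in\IH_g$ we associate the \emph{symplectic lattice} $\Z^{2g}u$, which is well defined up to rotation by $K$, and the quadratic form $Q_Z(v):=|vu|^2$ on $\Z^{2g}$. It has determinant $1$, and $Q_{\gamma\cdot Z}(v)=Q_Z(v\gamma)$ for all $\gamma\in\Gamma$. Since $Y^{-1}=CC^t+DD^t$, the vector $v_0:=(0,\dots,0,1)$ satisfies
\begin{equation}\label{Qv0}
Q_Z(v_0)=(Y^{-1})_{gg}\,.
\end{equation}

Given a bounded measurable function $\chi:\,]0,+\infty[\,\to\R$ with compact support, its \emph{Siegel transform} is the function on $\A_g$ defined by
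\begin{equation}\label{Thetadef}
\Theta_\chi(Z):=\frac12\sum_{v\in\Z^{2g}\text{ primitive}}\chi\big(Q_Z(v)\big)\,.
\end{equation}
For $\ell>0$, we set
\begin{equation}\label{Lambdadef}
\Lambda(\ell):=\frac{(\pi\ell)^g}{2\,\zeta(2g)\,g!}=\Big(\frac{\tau_g\,\ell}{4\pi}\Big)^g\,,
\end{equation}
which is the volume of the ball of radius $\sqrt\ell$ in $\R^{2g}$ divided by $2\,\zeta(2g)$. We write $d\Lambda$ for the measure $\Lambda'(\ell)\,d\ell$.

\begin{theorem}[{\cite[Th.\,1]{KY21}}]\label{KYth}
For any $\chi$ as above, we have
\begin{equation}\label{moments}
\IE[\Theta_\chi]=\int_0^\infty\chi\,d\Lambda\quad\text{and}\quad\IV[\Theta_\chi]\leq 2\int_0^\infty\chi^2\,d\Lambda\,.
\end{equation}
\end{theorem}

The first formula is the symplectic version of Siegel's mean value theorem, recalled in \cite{KY21}. For the second, Kelmer and Yu construct an isometry $\iota$ of the space of even functions in $L^2(\R^{2g})$ such that, for any even bounded real function $\psi$ with compact support, the sum of $\psi$ over the primitive vectors of a random symplectic lattice has variance
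\[
\frac{2}{\zeta(2g)}\int_{\R^{2g}}\big(\psi^2+\psi\,\iota(\psi)\big)\leq\frac{4}{\zeta(2g)}\int_{\R^{2g}}\psi^2\,.
\]
For $\psi:=\frac12\chi(|\cdot|^2)$, this is the inequality in \eqref{moments}.

\subsection{Decay of matrix coefficients}\label{gapsec}

Embed $\mathrm{SL}(2,\R)$ in $G$ as the subgroup acting on the coordinates of index $g$ and $2g$ of $\R^{2g}$. For $r\geq 0$ and $\alpha\in\R$, let $a_r\in G$ be the image of $\diag(e^{r/2},e^{-r/2})$, and let $\kappa_\alpha\in K$ be the image of the rotation of angle $\alpha$. The \emph{Harish-Chandra function} of the hyperbolic plane is
\begin{equation}\label{Xidef}
\Xi(r):=\frac1{2\pi}\int_0^{2\pi}\frac{d\alpha}{\sqrt{\cosh r+\sinh r\cos\alpha}}\,.
\end{equation}
Expanding the integrand gives $\Xi(r)=1-r^2/16+O(r^3)$ as $r\to 0$.

\begin{theorem}[{\cite[Th.\,1.1]{Oh02}}]\label{Ohth}
Let $\varrho$ be a unitary representation of $G$ without non-zero invariant vectors. Then for any $K$-invariant vector $\varphi$ and any $r\geq 0$, we have
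\begin{equation}\label{Ohfla}
|\langle\varrho(a_r)\varphi,\varphi\rangle|\leq\Xi(r)\,\langle\varphi,\varphi\rangle\,.
\end{equation}
\end{theorem}

This is the case of Oh's theorem in which the strongly orthogonal system consists of the highest root alone. Indeed, $a_r$ is conjugate under $K$ to a dominant element on which this root takes the value $e^r$. What matters for us is that \eqref{Ohfla} does not depend on $g$.

\section{Horospherical means}\label{horsec}

In \cref{circlesec}, we describe the circle action at the boundary and define the means of a function over the level sets of its moment map. In \cref{equisec}, we bound the deviation of these means from the mean over $\A_g$. In \cref{decaysec}, we show that the means of the norm of a cusp form decay in the forbidden region.

\subsection{The circle action at the boundary}\label{circlesec}

For $Z\in\IH_g$ as in \eqref{blocks}, write $Y':=\im Z'$ and
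\[
b:=(Z',z)\,,\qquad\theta:=\re w\,,\qquad y:=\im w-(\im z)^t\,(Y')^{-1}\,(\im z)\,.
\]
Setting $\mathcal B:=\IH_{g-1}\times\C^{g-1}$, the map $Z\mapsto(b,\theta,y)$ is a diffeomorphism from $\IH_g$ onto $\mathcal B\times\R\times\,]0,+\infty[$, and we write $Z(b,\theta,y)$ for its inverse. Since $y$ is the Schur complement of $Y'$ in $Y$, formula \eqref{Qv0} gives
\begin{equation}\label{Schur}
\det Y=y\,\det Y'\quad\text{and}\quad\ell:=Q_Z(v_0)=1/y\,.
\end{equation}
Hence, if $d\beta$ denotes $(\det Y')^{-g-1}$ times the Lebesgue measure of $\mathcal B$, we have
\begin{equation}\label{meas}
(\det Y)^{-g-1}\,dX\,dY=y^{-g-1}\,dy\,d\theta\,d\beta(b)\,.
\end{equation}

Let $\Gamma_0\subset\Gamma$ be the stabilizer of $\{\pm v_0\}$, which is the product of $\{\pm I\}$ with the Jacobi group. It preserves $y$, acts on $\mathcal B$ through $\Sp(2g-2,\Z)\ltimes\Z^{2g-2}$, and shifts $\theta$ by a function of $b$. Up to sign, the elements acting trivially on $\mathcal B$ are the integer translations of $\theta$. Thus, if $\DD\subset\mathcal B$ is a measurable fundamental domain for the action on $\mathcal B$, then
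\begin{equation}\label{funddom}
\DD\times[0,1[\,\times\,]0,+\infty[
\end{equation}
is a fundamental domain for $\Gamma_0$ in $\IH_g$. The volume $\beta(\DD)$ is finite, as $\A_{g-1}$ has finite volume and $\DD$ fibres over it in compact tori modulo $\pm1$.

The translations of $\theta$ define an action of $\R/\Z$ on $\Gamma_0\backslash\IH_g$. Its moment map for the curvature form of the Petersson norm in weight $1$ is $\ell/4\pi$, up to the sign convention. This interpretation motivates the next definition, but is not needed in the proofs.

\begin{defi}\label{hdef}
The \emph{horospherical mean} of a bounded measurable function $f:\A_g\to\R$ is the bounded function defined for $\ell>0$ by
\[
h_f(\ell):=\frac1{\beta(\DD)}\int_\DD\int_0^1f\big(Z(b,\theta,1/\ell)\big)\,d\theta\,d\beta(b)\,.
\]
\end{defi}

\begin{prop}\label{unfoldprop}
For any bounded measurable $f:\A_g\to\R$ and any $\chi$ as in \eqref{Thetadef}, we have
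\begin{equation}\label{unfold}
\IE[f\,\Theta_\chi]=\int_0^\infty h_f\,\chi\,d\Lambda\,.
\end{equation}
\end{prop}
\begin{proof}
By linearity, we may assume $f$ and $\chi$ non-negative. Since $\Gamma$ acts transitively on primitive vectors, the map $\gamma\mapsto\pm v_0\gamma$ identifies $\Gamma_0\backslash\Gamma$ with the set of primitive vectors up to sign, so that
\[
\Theta_\chi(Z)=\sum_{\gamma\in\Gamma_0\backslash\Gamma}\chi\big(Q_{\gamma\cdot Z}(v_0)\big)\,.
\]
We unfold this sum to an integral over \eqref{funddom}. Using \eqref{Schur} and \eqref{meas}, we get a constant $c>0$, independent of $f$ and $\chi$, such that
\[
\IE[f\,\Theta_\chi]=c\int_0^\infty h_f(\ell)\,\chi(\ell)\,\ell^{g-1}\,d\ell\,.
\]
Taking $f=1$ and comparing with the first formula of \eqref{moments} shows that $c\,\ell^{g-1}d\ell=d\Lambda$.
\end{proof}

\subsection{Equidistribution of horospheres}\label{equisec}

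Proposition~\ref{unfoldprop} says that $f\mapsto h_f$ is the adjoint of the Siegel transform. The bound on the variance in Theorem~\ref{KYth} therefore has the following dual form.

\begin{prop}\label{equiprop}
For any bounded measurable $f:\A_g\to\R$, we have
\begin{equation}\label{Bessel}
\int_0^\infty\big(h_f-\IE[f]\big)^2\,d\Lambda\leq 2\,\IV[f]\,.
\end{equation}
\end{prop}
\begin{proof}
Let $J\subset\,]0,+\infty[$ be a compact interval, and let $\chi$ be equal to $h_f-\IE[f]$ on $J$ and to $0$ elsewhere. By \eqref{unfold}, \eqref{moments} and the Cauchy--Schwarz inequality,
\[
\begin{split}
\int_0^\infty\chi^2\,d\Lambda&=\IE[f\,\Theta_\chi]-\IE[f]\,\IE[\Theta_\chi]\\
&\leq\IV[f]^{\frac12}\,\IV[\Theta_\chi]^{\frac12}\leq\IV[f]^{\frac12}\Big(2\int_0^\infty\chi^2\,d\Lambda\Big)^{\frac12}\,.
\end{split}
\]
The left-hand side is finite, hence at most $2\,\IV[f]$. Letting $J$ exhaust $]0,+\infty[$ gives \eqref{Bessel}.
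\end{proof}

\subsection{Decay in the forbidden region}\label{decaysec}

Let now $F\in M_k$ be a non-zero cusp form. For any $p>0$, we set
\begin{equation}\label{fdef}
m:=\ord F\,,\qquad\ell_0:=\frac{4\pi m}{k}\,,\qquad f_p:=\|F\|^{2p/k}\,,
\end{equation}
so that $f_p$ is a bounded, continuous and non-negative function on $\A_g$. The next result is the only place where we use the vanishing order of $F$.

\begin{prop}\label{decayprop}
For any $p>0$, the function $\ell\mapsto\ell^{\,p}\,e^{p\ell_0/\ell}\,h_{f_p}(\ell)$ is non-decreasing on $]0,+\infty[$. Furthermore, the function
\begin{equation}\label{Udef}
\sigma\longmapsto\exp\Big(\frac{p\,\sigma^2}{2g^2}\Big)\,h_{f_p}\big(\ell_0\,e^{-\sigma/g}\big)
\end{equation}
is non-increasing on $[0,+\infty[$.
\end{prop}
\begin{proof}
Fix $b=(Z',z)\in\mathcal B$, and set $y_b:=(\im z)^t(Y')^{-1}(\im z)$ and $q:=e^{2\pi iw}$, so that $|q|=e^{-2\pi(y+y_b)}$. By \eqref{FJ}, we can write $F(Z)=q^m\,\Phi_b(q)$, where $\Phi_b$ is holomorphic on the disc $\{|q|<e^{-2\pi y_b}\}$. Using \eqref{Schur}, we get
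\begin{equation}\label{fsplit}
y^{-p}\,e^{p\ell_0y}\,f_p\big(Z(b,\theta,y)\big)=(\det Y')^p\,e^{-p\ell_0y_b}\,|\Phi_b(q)|^{2p/k}\,.
\end{equation}
The function $|\Phi_b|^{2p/k}$ is subharmonic, so its mean over a circle centered at $0$ is a non-decreasing function of the radius. The integral of \eqref{fsplit} over $\theta\in[0,1]$ is therefore non-increasing in $y$. Integrating over $b\in\DD$ and setting $y=1/\ell$ proves the first claim.

Substituting $\ell=\ell_0e^{-x}$, the first claim says that the non-negative function
\[
x\longmapsto e^{p(e^x-x)}\,h_{f_p}(\ell_0e^{-x})
\]
is non-increasing. Since $e^x-1-x\geq 0$, the positive function $e^{-p(e^x-x-x^2/2)}$ is non-increasing as well. Multiplying the two and setting $x=\sigma/g$ proves the second claim.
\end{proof}

\begin{rmk}\label{maxrmk}
The classical method amounts to taking the maximum of \eqref{fsplit} over $\theta$ instead of its mean, which is again non-increasing in $y$. Let $Z$ be a point where $\|F\|$ attains its maximum, chosen in its $\Gamma$-orbit so that $v_0$ is a shortest non-zero vector for $Q_Z$. If $Q_Z(v_0)<\ell_0$, then decreasing $y$ slightly would produce a larger value of $\|F\|$. Hence $\ell_0\leq Q_Z(v_0)\leq\gamma_{2g}$, that is $k/m\geq 4\pi/\gamma_{2g}$. Blichfeldt's estimate $\gamma_{2g}\leq\frac2\pi((g+1)!)^{1/g}$ then gives the bound \eqref{BG} of Bakker and Grushevsky. This argument has to allow for the densest symplectic lattice, whereas the means $h_{f_p}$ only involve typical ones.
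\end{rmk}

\section{Slopes}\label{slopesec}

In \cref{concsec}, we bound the variance of the functions $f_p$ uniformly in the cusp form and in the genus. We combine this with the results of \cref{horsec} in \cref{effsec} to bound the effective slope from below, and we complete the proof of Theorem~\ref{mainth} in \cref{movsec}.

\subsection{Concentration of the Petersson norm}\label{concsec}

\begin{prop}\label{concprop}
For any non-zero cusp form $F\in M_k$ and any $p>0$, the function $f_p$ defined in \eqref{fdef} satisfies
\begin{equation}\label{conc}
\IV[f_p]\leq 4p\,\IE[f_p^2]\,.
\end{equation}
In particular, $\IV[f_{1/8}]\leq\IE[f_{1/8}]^2$.
\end{prop}
\begin{proof}
Fix $u=\left(\begin{smallmatrix}A&B\\ C&D\end{smallmatrix}\right)\in G$. For $\xi\in\C$ with $|\xi|<1$, set
\[
Z_\xi:=\diag\Big(i,\dots,i,\,i\,\frac{1+\xi}{1-\xi}\Big)\in\IH_g\,,\quad\text{so that}\quad\det\im Z_\xi=\frac{1-|\xi|^2}{|1-\xi|^2}\,.
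\]
The function
\[
\Psi_u(\xi):=(1-\xi)^{-k}\,\det(CZ_\xi+D)^{-k}\,F(u\cdot Z_\xi)
\]
is holomorphic on the unit disc, and by \eqref{imtransf} we have
\begin{equation}\label{discfla}
f_p(u\cdot Z_\xi)=(1-|\xi|^2)^p\,|\Psi_u(\xi)|^{2p/k}\,.
\end{equation}
Let $r>0$. As $\alpha$ runs over $[0,2\pi]$, we have $\kappa_\alpha a_r\cdot iI=Z_\xi$, where $\xi$ runs twice at constant speed over the circle $\{|\xi|=\tanh(r/2)\}$. Viewing $f_p$ as a function on $\Gamma\backslash G$, formula \eqref{discfla} and the mean value inequality for the subharmonic function $|\Psi_u|^{2p/k}$ give
\begin{equation}\label{submean}
\frac1{2\pi}\int_0^{2\pi}f_p(u\,\kappa_\alpha a_r)\,d\alpha\geq\cosh(r/2)^{-2p}\,f_p(u)\,.
\end{equation}

Let $\varrho$ be the representation of $G$ on $L^2(\Gamma\backslash G)$ by right translations. We multiply \eqref{submean} by $f_p(u)\geq 0$ and integrate over $u\in\Gamma\backslash G$. Since $f_p$ is right $K$-invariant, the change of variable $u\mapsto u\kappa_\alpha^{-1}$ shows that the contribution of each $\alpha$ is the same, and we obtain
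\begin{equation}\label{coeflow}
\langle\varrho(a_r)f_p,f_p\rangle\geq\cosh(r/2)^{-2p}\,\IE[f_p^2]\,.
\end{equation}
On the other hand, the orthogonal complement of the constants in $L^2(\Gamma\backslash G)$ has no non-zero invariant vector. Applying Theorem~\ref{Ohth} to $\varphi=f_p-\IE[f_p]$, we get
\begin{equation}\label{coefup}
\langle\varrho(a_r)f_p,f_p\rangle\leq\IE[f_p]^2+\Xi(r)\,\IV[f_p]=\IE[f_p^2]-\big(1-\Xi(r)\big)\,\IV[f_p]\,.
\end{equation}
Together, \eqref{coeflow} and \eqref{coefup} give
\[
\big(1-\Xi(r)\big)\,\IV[f_p]\leq\big(1-\cosh(r/2)^{-2p}\big)\,\IE[f_p^2]\,.
\]
As $r\to0$, the two factors depending on $r$ are equivalent to $r^2/16$ and $p\,r^2/4$ respectively, which proves \eqref{conc}. For $p=1/8$, it reads $2\,\IV[f_p]\leq\IV[f_p]+\IE[f_p]^2$, which is the last claim.
\end{proof}

\subsection{The effective slope}\label{effsec}

The following theorem says that a random symplectic lattice has on average at most polynomially many primitive vectors in the forbidden region of a cusp form.

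\begin{theorem}\label{effth}
Any non-zero cusp form $F\in M_k$ satisfies
\begin{equation}\label{efffla}
\Big(\frac{\tau_g\,\ord F}{k}\Big)^g\leq 32\,g^4+32\,g^2+12\leq 41\,g^4\,.
\end{equation}
\end{theorem}
\begin{proof}
Recall the notation \eqref{fdef}. By \eqref{Lambdadef}, the left-hand side of \eqref{efffla} is $\Lambda(\ell_0)$. Set $f:=f_{1/8}$. Multiplying $F$ by a constant, we may assume that $\IE[f]=1$, and then $\IV[f]\leq 1$ by Proposition~\ref{concprop}. For $\sigma\geq 0$, set
\[
H(\sigma):=h_f\big(\ell_0\,e^{-\sigma/g}\big)\,.
\]
Since $\Lambda(\ell_0e^{-\sigma/g})=\Lambda(\ell_0)\,e^{-\sigma}$, restricting the integral in Proposition~\ref{equiprop} to $]0,\ell_0]$ gives
\begin{equation}\label{Hupper}
\Lambda(\ell_0)\int_0^\infty\big(H(\sigma)-1\big)^2\,e^{-\sigma}\,d\sigma\leq 2\,.
\end{equation}

We now bound this integral from below. Set $\epsilon:=1/(8g^2)$. By Proposition~\ref{decayprop}, the function $U(\sigma):=e^{\epsilon\sigma^2/2}H(\sigma)$ is non-negative and non-increasing on $[0,+\infty[$. Consider the polynomial
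\[
R(\sigma):=1-\sigma-\epsilon\,\sigma^2\,.
\]
It has a single positive root $\sigma_0$, is positive on $[0,\sigma_0[$ and is negative on $]\sigma_0,+\infty[$. Hence $(U-U(\sigma_0))\,R\geq 0$ on $[0,+\infty[$. Moreover, $R(\sigma)\,e^{-\sigma-\epsilon\sigma^2/2}$ is the derivative of $\sigma\,e^{-\sigma-\epsilon\sigma^2/2}$, so that its integral over $[0,+\infty[$ vanishes. It follows that
\begin{equation}\label{HRpos}
\int_0^\infty H\,R\,e^{-\sigma}\,d\sigma=\int_0^\infty\big(U-U(\sigma_0)\big)\,R\;e^{-\sigma-\epsilon\sigma^2/2}\,d\sigma\geq 0\,.
\end{equation}
From $\int_0^\infty\sigma^je^{-\sigma}d\sigma=j!$, we compute
\begin{equation}\label{Rmoments}
\int_0^\infty R\,e^{-\sigma}\,d\sigma=-2\epsilon\quad\text{and}\quad\int_0^\infty R^2\,e^{-\sigma}\,d\sigma=1+8\epsilon+24\epsilon^2\,.
\end{equation}
By \eqref{HRpos} and \eqref{Rmoments}, we have $\int_0^\infty(H-1)\,R\,e^{-\sigma}d\sigma\geq 2\epsilon$, and the Cauchy--Schwarz inequality gives
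\begin{equation}\label{Hlower}
\int_0^\infty\big(H(\sigma)-1\big)^2\,e^{-\sigma}\,d\sigma\geq\frac{4\epsilon^2}{1+8\epsilon+24\epsilon^2}\,.
\end{equation}
Comparing \eqref{Hupper} with \eqref{Hlower}, we conclude that
\[
\Lambda(\ell_0)\leq\frac1{2\epsilon^2}+\frac4\epsilon+12=32\,g^4+32\,g^2+12\,,
\]
and this is at most $41\,g^4$ for $g\geq 2$.
\end{proof}

Theorem~\ref{effth} establishes \eqref{ordmain}, which is trivial when $\ord F=0$. Together with Theorem~\ref{Taith}, it gives
\begin{equation}\label{twosided}
(41\,g^4)^{-1/g}\,\tau_g\leq s_g\leq\tau_g\,.
\end{equation}
Since $(41\,g^4)^{-1/g}=1+O(g^{-1}\log g)$, the first formula of \eqref{asymain} follows from \eqref{taudef}.

\subsection{Moving divisors and covering curves}\label{movsec}

Let us assume that $g\geq 4$, and recall two facts from \cite[\S\,2]{GIMS24}. First, every non-constant Siegel modular form is a product of \emph{prime} forms, whose zero divisors in $\A_g$ are irreducible, and both the weight and the vanishing order are additive under products. Second, if $P$ and $P'$ are non-proportional prime forms, then $s_g^{\mov}$ is at most the larger of their two slopes.

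\begin{theorem}\label{movth}
For any $g\geq 4$, we have
\begin{equation}\label{movfla}
\frac{\tau_g}{s_g^{\mov}}\geq 2^{-1/g}-\frac{\log 2}{N}\,\big(41\,g^4\big)^{1/g}\,.
\end{equation}
In particular, $s_g\leq s_g^{\mov}\leq\big(1+O(g^{-1})\big)\,\tau_g$ as $g\to\infty$.
\end{theorem}
\begin{proof}
Set $t_0:=1/s_g^{\mov}$, $t_1:=1/s_g$ and $t:=2^{-1/g}/\tau_g$, so that $t<t_1$ by \eqref{twosided}. If $t\leq t_0$, then \eqref{movfla} is clear. We may thus assume that $t_0<t<t_1$, and set
\[
\vartheta:=\frac{t-t_0}{t_1-t_0}\in\,]0,1[\,.
\]
Since $s_g<s_g^{\mov}$, there is a prime form $P$ of slope less than $s_g^{\mov}$. By the second fact above, it is unique up to a constant. Let $a>0$ be its weight.

Any non-zero $F\in M_k[tk]$ can be written as $F=P^jF'$, where $F'$ is constant or a product of prime forms of slope at least $s_g^{\mov}$. Then
\[
tk\leq\ord F\leq t_1\,ja+t_0\,(k-ja)\,,
\]
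which means that $ja\geq\vartheta k$. If $j_k$ denotes the largest even integer not exceeding $\vartheta k/a$, we deduce that
\[
M_k[tk]\subset P^{j_k}\,M_{k-j_ka}\,.
\]
For $k$ even, the weight $k-j_ka=(1-\vartheta)k+O(1)$ is even as well. Hence \eqref{dimMk} and \eqref{Taicount} give
\[
\frac12=1-(t\,\tau_g)^g\leq(1-\vartheta)^N\leq e^{-\vartheta N}\,.
\]
Thus $\vartheta\leq(\log 2)/N$, and $t_0\geq t-t_1(\log 2)/N$. Since $t_1\tau_g\leq(41\,g^4)^{1/g}$ by \eqref{twosided}, this proves \eqref{movfla}.
\end{proof}

Theorem~\ref{movth} and \eqref{twosided} imply the second formula of \eqref{asymain}, and the proof of Theorem~\ref{mainth} is complete.

We end with the dual statement for curves. By Shepherd-Barron \cite{SB06}, the variety $\overline\A_g$ is projective and the classes $\lambda$ and $\delta$ are $\Q$-Cartier. The class $\lambda$ is big and nef, being the pullback of an ample class on the Satake compactification. By a \emph{covering curve}, we mean a general member of an algebraic family of irreducible curves covering a dense subset of $\overline\A_g$. Such a curve $C$ meets $\A_g$, so that $\lambda\cdot C>0$.

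\begin{cor}\label{curvecor}
As $g\to\infty$, the supremum over all covering curves $C\subset\overline\A_g$ satisfies
\[
\sup_C\,\frac{\delta\cdot C}{\lambda\cdot C}=\frac{4\pi^2e}{g}\Big(1+O\Big(\frac{\log g}{g}\Big)\Big)\,.
\]
\end{cor}
\begin{proof}
By Theorem~\ref{mainth}, it is enough to show that the supremum equals $s_g$. A covering curve has non-negative intersection with every effective divisor, so the supremum is at most $s_g$.

Conversely, let $0<s<s_g$ be rational, and let $\varpi:\widetilde\A_g\to\overline\A_g$ be a resolution of singularities. If $\varpi^*(s\lambda-\delta)$ were pseudoeffective, then $\varpi^*(s'\lambda-\delta)$ would be big for any rational $s'\in\,]s,s_g[$. A non-zero section of one of its multiples would be a modular form of slope at most $s'$, contradicting \eqref{sgdef}. By the theorem of Boucksom, Demailly, P\u aun and Peternell \cite[Th.\,0.2]{BDPP13}, a line bundle on a projective manifold which is not pseudoeffective has negative degree on the members of some covering family of curves. The images of these curves by $\varpi$ satisfy $\delta\cdot C>s\,\lambda\cdot C$.
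\end{proof}

\begin{thebibliography}{99}

\bibitem{BG26}
B.~Bakker and S.~Grushevsky, \emph{The asymptotic slopes of $\overline{\mathcal M}_g$ and $\overline{\mathcal A}_g$}, arXiv:2612.02343 (2026).

\bibitem{BDPP13}
S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem{CFM13}
D.~Chen, G.~Farkas and I.~Morrison, \emph{Effective divisors on moduli spaces of curves and abelian varieties}, A celebration of algebraic geometry, Clay Math. Proc. \textbf{18}, Amer. Math. Soc., 2013, 131--169.

\bibitem{Eic75}
M.~Eichler, \emph{\"Uber die Anzahl der linear unabh\"angigen Siegelschen Modulformen von gegebenem Gewicht}, Math. Ann. \textbf{213} (1975), 281--291.

\bibitem{Fre83}
E.~Freitag, \emph{Siegelsche Modulfunktionen}, Grundlehren Math. Wiss. \textbf{254}, Springer, 1983.

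\bibitem{GM83}
M.~Gromov and V.~D.~Milman, \emph{A topological application of the isoperimetric inequality}, Amer. J. Math. \textbf{105} (1983), 843--854.

\bibitem{Gru09}
S.~Grushevsky, \emph{Geometry of $\A_g$ and its compactifications}, Algebraic geometry, Seattle 2005, Proc. Sympos. Pure Math. \textbf{80}, Part 1, Amer. Math. Soc., 2009, 193--234.

\bibitem{GIMS24}
S.~Grushevsky, T.~Ibukiyama, G.~Mondello and R.~Salvati Manni, \emph{Differentiating Siegel modular forms and the moving slope of $\A_g$}, Int. Math. Res. Not. (2024), arXiv:2207.04139.

\bibitem{KL78}
G.~A.~Kabatiansky and V.~I.~Levenshtein, \emph{Bounds for packings on a sphere and in space}, Problems Inform. Transmission \textbf{14} (1978), 1--17.

\bibitem{KY21}
D.~Kelmer and S.~Yu, \emph{The second moment of the Siegel transform in the space of symplectic lattices}, Int. Math. Res. Not. (2021), arXiv:1802.09645.

\bibitem{Oh02}
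H.~Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113} (2002), 133--192.

\bibitem{PY00}
C.~Poor and D.~S.~Yuen, \emph{Linear dependence among Siegel modular forms}, Math. Ann. \textbf{318} (2000), 205--234.

\bibitem{RS17}
J.~Ross and M.~Singer, \emph{Asymptotics of partial density functions for divisors}, J. Geom. Anal. \textbf{27} (2017), 1803--1854.

\bibitem{Sar81}
P.~Sarnak, \emph{Asymptotic behavior of periodic orbits of the horocycle flow and Eisenstein series}, Comm. Pure Appl. Math. \textbf{34} (1981), 719--739.

\bibitem{SB06}
N.~I.~Shepherd-Barron, \emph{Perfect forms and the moduli space of abelian varieties}, Invent. Math. \textbf{163} (2006), 25--45.

\bibitem{Sie39}
C.~L.~Siegel, \emph{Einf\"uhrung in die Theorie der Modulfunktionen $n$-ten Grades}, Math. Ann. \textbf{116} (1939), 617--657.

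\bibitem{Tai82}
Y.-S.~Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}, Invent. Math. \textbf{68} (1982), 425--439.

\bibitem{Wan26}
H.~Wang, \emph{The Kodaira dimension and minimal models of $\A_6$}, arXiv:2610.40136 (2026).

\bibitem{ZZ19}
S.~Zelditch and P.~Zhou, \emph{Interface asymptotics of partial Bergman kernels on $S^1$-symmetric K\"ahler manifolds}, J. Symplectic Geom. \textbf{17} (2019), 793--856.

\end{thebibliography}

\end{document}
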